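# Complex- and quaternion-hyperbolic reflection groups in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the automorphism group of the selfdual Lorentzian lattice $I_{n,1}$ is generated by reflections for $2\le n\le60$ over the Eisenstein integers, and for $2\le n\le70$ over the Hurwitz integers. This gives finite-covolume reflection groups on $\mathbb CH^n$ and $\mathbb HH^n$ in all these dimensions. The largest dimensions known before were $13$ and $7$. The proof uses Siegel's formula to show that most pairs of nearby short roots are equivalent under reflections, and a spectral gap to pass from most pairs to all pairs.

## 1. Introduction

Allcock [1] proved that reflections generate a subgroup of finite index in $\operatorname{Aut}I_{n,1}$ for $n=1,2,3,4,7$ over the Eisenstein integers $\mathcal E$, and for $n=1,2,3,5$ over the Hurwitz integers $\mathcal H$. Using other lattices he found finite-covolume reflection groups on $\mathbb CH^{13}$ and $\mathbb HH^7$ [2]. Basak [3] added an example on $\mathbb CH^9$, and recently $\operatorname{Aut}I^{\mathcal E}_{12,1}$ was shown to be a reflection group by means of a period map [13, Thm. B]. To our knowledge there were no examples beyond $\mathbb CH^{13}$ and $\mathbb HH^7$.

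**Theorem 1.1.** *The group $\operatorname{Aut}I^{\mathcal E}_{n,1}$ is generated by reflections in vectors of positive norm for $2\le n\le60$. The same holds for $\operatorname{Aut}I^{\mathcal H}_{n,1}$ for $2\le n\le70$.*

These groups are arithmetic and so have finite covolume. In contrast, Vinberg [15] proved that real hyperbolic space has no arithmetic reflection groups in dimensions $\ge30$, and the largest known real example is Borcherds' in dimension $21$ [5]. We do not claim that $60$ and $70$ are optimal. We have not decided whether there is any upper bound, and we do not treat the Gaussian lattices.

The proofs in [1] and [2] rest on exceptional coverings of Euclidean space by balls. Ours is an induction on $n$, which reduces the problem to showing that the reflection group is transitive on vectors of norm $1$. Two such vectors are equivalent if their inner product has absolute value at most $2$. Almost every pair with a somewhat larger inner product can be joined by a short chain of equivalent pairs, and this can be iterated.

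In the quaternionic case Corlette's gap theorem then finishes the proof. That theorem has no complex analogue, so there we combine Bochner's formula with the spectral gap of the congruence quotient. Comparing a Bochner formula with a spectral gap is a familiar technique, and Frączyk and Lowe [8] use spectral gaps in a related way to show that minimal submanifolds are large. Our averaging estimates are too weak in small dimensions, which need separate arguments.

Sections 2 and 3 contain background, and Section 4 finds some elements of the reflection group. Sections 5 and 6 treat $n\le16$ over $\mathcal E$ and $n\le8$ over $\mathcal H$. Sections 7 and 8 treat the remaining dimensions. All numerical assertions are evaluations of the elementary formulas displayed with them.

## 2. Lattices

We follow the conventions of [1]. The ring $\mathcal R$ is $\mathcal E$ or $\mathcal H$, and $\mathbb K=\mathcal R\otimes\mathbb R$. We write $\omega$ for a unit of order $3$, $\theta=\omega-\bar\omega$, and $\chi$ for the nontrivial character modulo $3$. In the two cases put
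$$d=1,\ \varpi=\theta;\qquad d=2,\ \varpi=1+i,$$
and set $\gamma=2\pi/|\varpi|$. Let $r(u)$ be the number of $a\in\mathcal R$ with $|a|^2=u$, divided by the number of units.

Lattices are integral Hermitian right $\mathcal R$-modules, and $v^2=\langle v|v\rangle$. Short and long roots have norms $1$ and $2$. A lattice $M$ is *cyclic of determinant $D$* if $M^*/M\cong\mathcal R/D\mathcal R$. Each completion $M_p$ is then the sum of a 1-dimensional lattice and a selfdual one. Let $G(M)$ be the group of automorphisms acting trivially on $M^*/M$. These extend, by the identity on $M^\perp$, to any lattice containing $M$.

**Lemma 2.1.** *Let $M$ be a Lorentzian $\mathcal E$-lattice of dimension at least $2$.*

*(i) If every $M_p$ contains a short root, so does $M$. The same holds for primitive vectors of $M^*$ of a given positive norm.*

*(ii) If $M$ is cyclic of dimension at least $3$, then $G(M)$ is transitive on its short roots. If also $3\nmid D$, then $M$ is determined by its dimension and determinant.*

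*Proof:* These are standard consequences of strong approximation for special unitary groups [14]. We give the local input for transitivity. Let $e,f$ be short roots of $M_p$. After a reflection in $f$, we may suppose that $c=1-\langle f|e\rangle$ is a unit. Then
$$x\mapsto x-(e-f)\langle e-f|x\rangle/c$$
lies in $G(M_p)$ and carries $e$ to $f$. Since $e^\perp$ contains a vector of unit norm, we can correct the determinant of this map to $1$. Strong approximation for $SU(e^\perp)$ now applies. ∎

## 3. Hyperbolic space and Siegel's formula

Write $B(M)$ for the hyperbolic space of a Lorentzian lattice $M$, with curvature in $[-4,-1]$. We represent its points by vectors $x$ of norm $-1$. For a short root $f$ we have $\cosh^2\operatorname{dist}(x,f^\perp)=1+|\langle f|x\rangle|^2$. The Laplacian $\Delta$ is nonnegative.

We use the following theorem of Kostant and Corlette [7, §4]: *on any quotient of $\mathbb HH^n$ by a discrete group, $n\ge2$, the $L^2$ spectrum of $\Delta$ lies in $\{0\}\cup[8n,\infty)$.*

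We use Siegel's formula [16] for single vectors and for pairs. Fix a coset of $M$ in $M^*$ and a Gram matrix $T$ of size $m$. Sum a function $\phi$ over the independent $m$-tuples in the coset with Gram matrix $T$. *The average of this sum is*
$$\operatorname{covol}(M)^{-m}\prod_p\alpha_p(T)\int\phi\,d\mu_T .$$
Here $\mu_T$ is the quotient of Lebesgue measure by the measure on Gram matrices that gives the integral ones covolume $1$. The number $\alpha_p(T)$ is the density at $T$ of the Gram matrix of a random tuple from the $p$-adic coset. For definite $M$ the average is over the genus, with the usual mass weights. For Lorentzian $M$ it is over the arithmetic quotient of the real group. Primitivity conditions may be imposed on both sides. We write $\alpha=\prod\alpha_p$.

By Hensel's lemma, the primitive vectors of norm $t$ in a selfdual local lattice of dimension $k$ have density
$$1-x^k\quad(p\nmid t),\qquad(1-x^k)(1-x^{k-1})\quad(p\mid t).\tag{3.1}$$
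For $\mathcal E$ and $p\ne3$ we have $x=\chi(p)/p$. For $\mathcal H$ we have $x=p^{-2}$ if $p$ is odd and $x=-1/2$ if $p=2$. For $\mathcal E$ and $p=3$, the densities for $3\nmid t$ and $3\mid t$ are respectively
$$\begin{array}{lll}1\pm3^{(1-k)/2},&1-3^{1-k}&(k\text{ odd}),\\ 1\mp3^{-k/2},&1\pm2\cdot3^{-k/2}-3^{1-k}&(k\text{ even}).\end{array}\tag{3.2}$$
Applied to the selfdual summand, these give lower bounds for a coset of a cyclic lattice, provided that the norms on the coset are congruent to $t$ modulo $1$.

In the other direction, the density of the norm on any translate of a selfdual local lattice is at most
$$\alpha_p^+=1+\sum_{i\ge1}(p^i-p^{i-1})\,g_p^k\,p^{-idk},\tag{3.3}$$
where $g_p=|\varpi|^d$ for $p=|\varpi|^2$ and $g_p=1$ otherwise. This follows by taking absolute values of the Gauss sums in its Fourier expansion.

## 4. Reflections in Lorentzian lattices

From now on $L=I^{\mathcal R}_{n,1}$ with $n\ge2$, $\Gamma=\operatorname{Aut}L$, and $W$ is the normal subgroup generated by reflections.

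**Lemma 4.1.** *If $g\in\Gamma$ preserves the span of a primitive null vector $\rho$ and acts trivially on $\rho^\perp/\langle\rho\rangle$, then $g\in W$.*

*Proof:* Write $L=\Lambda\oplus II_{1,1}$ with $\rho=(0;0,1)$. Let $T_{x,z}$ be the translations of [1, §4], and let $J_\xi$ be left multiplication by the unit $\xi$ on $II_{1,1}$. Then $g$ has the form $J_\xi T_{x,z}$.

Let $R$ be the $(-\omega)$-reflection in $(0;1,-\omega)$ and $R'$ the biflection in $(0;1,1)$. The calculation in [1, Lemma 6.4] gives $RT_{0,-\theta}R'=J_{-\bar\omega}$. Hence $J_{-\bar\omega}$ commutes with all translations modulo $W$. Its commutator with $T_{x,z}$ is a translation by $x(-\omega-1)=x\bar\omega$. So $W$ contains a translation by every element of $\Lambda$.

Since $\Lambda$ is selfdual, the commutators of these translations include $T_{0,2\operatorname{Im}\xi}$ for every unit $\xi$. It follows that $J_{-\bar\omega}\in W$ for every choice of $\omega$, so all $J_\xi$ lie in $W$. This finishes the case of $\mathcal E$. Over $\mathcal H$, conjugation by $J_\omega$ shows that $T_{0,i}$, $T_{0,j}$ and $T_{0,k}$ agree modulo $W$. Their squares and their product lie in $W$, so they do too. ∎

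**Lemma 4.2.** *Short roots $e,f$ with $|\langle e|f\rangle|\le2$ are equivalent under $W$.*

*Proof:* After multiplying $f$ by a unit, we may suppose that $a=\langle e|f\rangle$ is $0$, $1$, $1+i$, $2+\omega$ or $2$, for a suitable $\omega$. For $a=0$ use the biflection in $e-f$. The case $a=1$ is [1, Lemma 6.5]. For $a=1+i$ the vector $\rho=e-f$ is null, and the translation $v\mapsto v+\rho i\langle\rho|v\rangle$ carries $e$ to $f$.

For $a=2+\omega$ the vector $x=e-f$ has norm $-1$. The isometry $S$ that fixes $x^\perp$ and sends $x$ to $-x\omega$ carries $e$ to $f$. Let $R$ be the $(-\bar\omega)$-reflection in $e$. On the $\mathcal E$-span of $e$ and $f$, the map $RS$ has trace $0$ and determinant $1$, so its square is $-1$. The complement of $x$ in this span is generated by a long root, with biflection $R'$. Hence $(RS)^2=S^3R'$, which gives $S\in W$.

For $a=2$ the biflection $S$ in the norm $-2$ vector $e-f$ exchanges $e$ and $f$. If $R$ is the $(-\omega)$-reflection in $e$, then $RS$ sends the null vector $\rho=e+f\omega$ to $\rho\bar\omega$ and fixes $\{e,f\}^\perp$. By Lemma 4.1, $S\in W$. ∎

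Theorem 1.1 is known for $\mathcal E$ and $n=2,3,4$ by [1, Thm. 6.6]. For $\mathcal H$ and $n=2,3,5$, Theorems 6.8 and 6.14 of [1] show that $\Gamma$ is generated by $W$ and translations, so Lemma 4.1 settles these cases.

For the remaining cases we use induction on $n$. The complement of any short root $e$ is $I_{n-1,1}$ [1, Thm. 7.1]. So $\Gamma$ is transitive on short roots, and **we may assume that the stabilizer $\Gamma_e$ lies in $W$.** Put
$$X=\Gamma\backslash B(L),\qquad Y=W\backslash B(L),\qquad q=[\Gamma:W]\le\infty .$$
Since $W$ contains the center of $\Gamma$, the orbifold covering $Y\to X$ has degree $q$. We scale volume so that $X$ has volume $1$. We must show that $q=1$.

## 5. Eisenstein lattices of small dimension

In this section $\mathcal R=\mathcal E$. Call a sublattice $M\subseteq L$ *good* if $G(M)\subseteq W$.

Let $\lambda$ be the line bundle of automorphic forms of weight $1$ on $B(M)$. The *degree* of a $G(M)$-invariant divisor is the volume of its quotient divided by the volume of the ball quotient, both measured by powers of $c_1(\lambda)$. Suppose $M$ has dimension $j$ and determinant $D$. The divisor $\sum w^\perp$, taken over the vectors of norm $t>0$ in a coset of $M$, has degree
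$$c_jt^{j-1}\alpha/D,\qquad c_j=\gamma^j/(j-1)!.\tag{5.1}$$
Indeed, by Siegel's formula the mean number of these hyperplanes within distance $R$ of a point is (5.1) times $\cosh^{2j-2}R-1$. The last factor is the volume of the $R$-tube per unit volume of hyperplane.

**Lemma 5.1.** *Let $M\subseteq L$ be Lorentzian of dimension at least $3$. Take finitely many $G(M)$-orbits of rational hyperplanes, with a positive integer weight $x_H$ on each orbit. Suppose that on each $H$ the divisor $\sum_{H'\ne H}x_{H'}(H'\cap H)$ has degree greater than $x_H$. Then the union of the hyperplanes has connected image in $(W\cap G(M))\backslash B(M)$.*

*Proof:* Let $X'$ be the quotient of $B(M)$ by a neat subgroup of finite index in $G(M)$, and let $Z$ be the weighted divisor on $X'$. The normal bundle of a hyperplane is $\lambda^{-1}$, up to a flat bundle. So the hypothesis says that $Z$ has positive degree on each of its components.

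If $\dim X'>2$, cut the Baily–Borel compactification by generic hyperplanes down to a surface $S$. Then $S$ is smooth, misses the cusps, and $\pi_1(S)\to\pi_1(X')$ is onto. If $\dim X'=2$, let $S$ be the smooth toroidal compactification. In that case the normal bundles still have the degree of $\lambda^{-1}$, by logarithmic adjunction and [11]. Distinct hyperplanes give disjoint branches along the boundary. The covering of $X'$ defined by $W$ extends unramified over $S$, by Lemma 4.1.

In either case $Z|_S$ has ample normal bundle. By the Hodge index theorem, it and its preimage in every connected finite covering are connected. Nori's weak Lefschetz theorem [12] says that the fundamental group of a connected divisor with ample normal bundle has image of finite index in $\pi_1(S)$. Together these facts show that $\pi_1(Z|_S)\to\pi_1(S)$ is onto. The lemma follows. ∎

**Lemma 5.2.** *Every cyclic Lorentzian $M\subseteq L$ of dimension $3$ and determinant $19$ is good.*

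*Proof:* By Lemma 2.1, $M=\langle x\rangle\oplus\langle u_1,u_2\rangle$, where $x^2=-1$ and $u_1,u_2$ have Gram matrix $\left(\begin{smallmatrix}4&1\\1&5\end{smallmatrix}\right)$. Put $u_3=u_1+u_2\omega$ and $u_4=u_1+u_2\bar\omega$, both of norm $8$. We first show that each $N_i=\langle x,u_i\rangle$ is good.

Write $N=N_i$, $u=u_i$ and $k=u^2\in\{4,5,8\}$. The group $G(N)$ acts faithfully on the disk $B(N)$. The vectors of norm $1/k$ in $u/k+N$ form one orbit, because each splits off a complement generated by a vector of norm $-1$. By (5.1), the orbit of the point $x$ therefore has degree
$$\delta_k=\frac9{k^2}\Bigl(1-\frac{\chi(k)}3\Bigr)\prod_{p\mid k}(1-p^{-2})^{-1}=\frac12,\ \frac12,\ \frac14 .$$
The stabilizer of this point has order $6$, and the canonical bundle is $\lambda^2$. So the quotient orbifold has Euler characteristic $-1/(3\delta_k)=-\frac23,-\frac23,-\frac43$.

The following vectors have norm $\pm1$, $\pm2$ or $0$, and give cone points or cusps of the indicated orders.

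| $k$ | vectors | orders |
|---|---|---|
| 4 | $x,\ x\theta+u,\ 2x+u$ | $6,6,\infty$ |
| 5 | $x,\ 2x+u,\ x\theta+u,\ x(3+\omega)+u$ | $6,6,2,2$ |
| 8 | $x,\ x(3+\omega)+u,\ x(3+\bar\omega)+u,\ 3x+u$ | $6,6,6,6$ |

These points are inequivalent. For $k=4,5$ they are distinguished by the norms of the primitive vectors representing them. For $k=8$, the complements in $N^*$ of the four vectors have generators in the classes $1,\,3+\bar\omega,\,3+\omega,\,3$ of $N^*/N=\mathcal E/8$, and no two of these differ by a unit.

Comparing Euler characteristics shows that each orbifold is a sphere with exactly the listed special points. Thus $G(N)$ is normally generated by all but any one of the local groups. For $k=4$, the second local group consists of reflections and the third lies in $W$ by Lemma 4.1. So $N_1$ is good, and $W$ contains the group of order $6$ attached to $x$. For $k=5$ and $8$, the first three local groups now lie in $W$. So all $N_i$ are good.

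Let $v_i$ generate $N_i^\perp$ in $M^*$. It has norm $u_i^2/19$ and generates $M^*/M$. Give the $G(M)$-orbits of the $v_i^\perp$ the weights $5,5,3,3$. All four hyperplanes pass through $x$. Since $\frac12\cdot11>5$ and $\frac14\cdot13>3$, Lemma 5.1 applies.

Suppose that distinct hyperplanes $v^\perp$ and $w^\perp$ meet, with $v\in G(M)v_i$ and $w\in G(M)v_j$. We claim that one $g\in G(M)$ carries $(v_i,v_j)$ to $(v,w)$. The inner products $\langle v|w\rangle$ and $\langle v_i|v_j\rangle$ agree modulo $\mathcal E$ and have absolute value at most $8/19$, so they are equal. In particular $i\ne j$.

The span of $v,w$ then has determinant $1/19$, or $3/19$ if $\{i,j\}=\{3,4\}$. Its complement in $M$ is generated by a vector $x'$ of norm $-1$, because $N_3$ has no primitive vector of norm $-3$. The span equals $x'^\perp\cap M^*$ in the first case. In the second case that lattice is its unique overlattice of index $3$ that is selfdual at $3$. So $(x,v_i,v_j)\mapsto(x',v,w)$ defines the required $g$.

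Put $W'=W\cap G(M)$. If $v\in W'v_i$, then $g\in W'G(N_i)=W'$, so $w\in W'v_j$. By connectedness $G(M)v_1=W'v_1$. Hence $G(M)=W'$. ∎

We now pass to larger dimensions. Let $M$ be cyclic Lorentzian of dimension $j+1\ge4$ and determinant $D$. If $3\mid D$, then $Dv^2$ modulo $3$ is the same for all generators $v$ of $M^*/M$; call it the *sign* of $M$. Let $D'$ be prime to $D$, and congruent to the sign if there is one.

By Lemma 2.1, the set $\mathcal V$ of primitive vectors of $M^*$ of norm $D'/D$ is nonempty. Fix $v\in\mathcal V$ and put $N=M\cap v^\perp$. Working at each prime shows that $N$ is cyclic of determinant $D'$, and that $w\mapsto a=D\langle v|w\rangle$ maps $M^*$ onto $\mathcal E$ with kernel $N$. The projection of $w$ to $N^*$ has norm $w^2-|a|^2/DD'$. In particular, $N$ has sign $-D$ if $3\mid D'$.

By (5.1), the other hyperplanes of $\mathcal V$ cut out on $B(N)$ a divisor of degree at least $\alpha_0\Sigma$, where
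$$\Sigma=\frac{c_j}{D'}\sum_{m\ge1}r(D'^2-mD)\Bigl(\frac m{D'}\Bigr)^{j-1}\tag{5.2}$$
and $\alpha_0$ is a lower bound for the products of local densities that occur.

We use $D'=D_j$ and $D=D_{j+1}$ from Table 5.1, with $D_{17}=1$ and $D_3=19$. An entry $m^{(r)}$ means that $r(D'^2-mD)=r$. The listed terms already give the stated bound.

| $j$ | $D_j$ | terms of (5.2) | $\Sigma>$ |
|---|---|---|---|
| 16 | 2 | $4^{(1/6)}$ | 1.8 |
| 15 | 5 | $12^{(1)}$ | 100 |
| 14 | 9 | $16^{(1)}$ | 2.1 |
| 13 | 16 | $28^{(1)}$ | 2.0 |
| 12 | 27 | $45^{(1)}$ | 1.3 |
| 11 | 41 | $62^{(2)}$ | 1.2 |
| 10 | 58 | $81^{(2)},80^{(2)}$ | 1.4 |
| 9 | 75 | $96^{(2)},86^{(6)}$ | 1.16 |
| 8 | 83 | $90^{(2)},87^{(4)},86^{(2)},84^{(4)}$ | 1.14 |
| 7 | 88 | $93^{(1)},92^{(1)},87^{(2)},84^{(2)},81^{(2)},75^{(6)}$ | 1.24 |
| 6 | 75 | $63^{(1)},62^{(3)},59^{(2)},54^{(2)},53^{(3)},51^{(2)},50^{(3)},47^{(2)},44^{(2)},42^{(2)},41^{(2)}$ | 1.09 |
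| 5 | 53 | $36^{(2)},34^{(4)},32^{(2)},31^{(1)},30^{(4)},28^{(2)},27^{(3)},26^{(2)},24^{(2)}$ | 1.2 |
| 4 | 42 | $31^{(1)},27^{(2)},25^{(2)},21^{(4)},19^{(2)},16^{(2)},13^{(2)}$ | 1.5 |

*Table 5.1.*

Let $\mathcal M_j$ be the class of cyclic Lorentzian sublattices of $L$ of dimension $j$ and determinant $D_j$, with sign $D_{j-1}$ if $3\mid D_j$. Whenever $3\mid D_j$ we have $D_{j-1}\equiv-D_{j+1}\pmod3$. So the construction takes $\mathcal M_{j+1}$ to $\mathcal M_j$.

**Lemma 5.3.** *Every member of $\mathcal M_3,\dots,\mathcal M_{17}$ is good.*

*Proof:* Lemma 5.2 treats $\mathcal M_3$. Suppose the claim holds for $\mathcal M_j$, and let $M\in\mathcal M_{j+1}$.

First we check that Lemma 5.1 applies to $\mathcal V$ with weights $1$. To bound $\alpha_p$, use (3.1) and (3.2) with $k=j$ if $p\nmid D'$, and with $k=j-1$ if $p\mid D'$.

When $3\mid D'$ and $j$ is even, we have the better bound $\alpha_3\ge1-3^{2-j}$. Indeed, if $\theta\nmid a$, the norm is uniformly distributed on the coset and $\alpha_3=1$. If $\theta\mid a$, the component of $w$ orthogonal to the selfdual summand of $N_3$ is a multiple of $v$ modulo $\theta$. The component in that summand must then have norm divisible by $3$, and (3.2) applies.

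Multiplying these bounds gives $\alpha_0=0.72$, $0.85$ and $0.94$ for $j=4$, $j=5$ and $j\ge6$. Thus $\alpha_0\Sigma>1$ in every row.

For $j=3$ we use the exact densities. Here $a$ is prime to $19$, so $\alpha_{19}=1$. Summing (3.1) and (3.2) over the divisibility of the vector shows that the degree is at least
$$\frac9{19^3}\sum_{m=1}^8r(361-42m)\sum_{k\mid m}k^2\bigl(3\chi(m/k)+\chi(k)\bigr)=\frac{9(12+104+96+156+400+102)}{6859}>1.14 .$$

Next we claim that if the hyperplanes of $v,w\in\mathcal V$ meet, then $S=M\cap\{v,w\}^\perp$ contains a short root. A selfdual local lattice represents $1$ if its dimension is at least $1$ for $p\ne3$, or at least $2$ for $p=3$. Now $S_p$ has a selfdual summand of dimension at least $j-3$, and at least $j-2$ if $p\nmid D'$. This settles $j\ge5$. For $j=3$ the determinant of $S$ divides $m\le8$, so $S_{19}$ is selfdual.

Only $p=3$ and $j=3,4$ remain. Suppose the form on $S/\theta S$ has rank $1$. Then this space is the orthogonal complement of a maximal isotropic subspace of $N/\theta N$ if $j=3$, or of $M/\theta M$ if $j=4$. By discriminants it represents $19$ or $-53$ respectively, and both are $1$ modulo $3$. Lemma 2.1 now proves the claim.

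For each $v\in\mathcal V$, the short roots of the good lattice $M\cap v^\perp$ lie in one $W$-orbit, by Lemma 2.1(ii). By the claim and Lemma 5.1, this orbit does not depend on $v$. If $e$ is such a root, then $G(M)e\subseteq We$. Hence $G(M)\subseteq W\Gamma_e=W$. ∎

**Proposition 5.4.** *We have $q=1$ for $\mathcal R=\mathcal E$ and $5\le n\le16$.*

*Proof:* The case $n=16$ is part of Lemma 5.3. Otherwise apply the same argument to $M=L$, with $D=1$ and $D'=D_n$. The single term $m=D'^2-1$ of (5.2) suffices. The resulting sign is correct except when $n=14$. In that case use two steps, with determinants $1,5,16$ and terms $m=24$ and $m=51$, to reach $\mathcal M_{13}$. ∎

## 6. Hurwitz lattices of small dimension

**Proposition 6.1.** *We have $q=1$ for $\mathcal R=\mathcal H$ and $n=4,6,7,8$.*

*Proof:* Put $y_f(x)=|\langle f|x\rangle|^2$, and let $F=\sum\exp(-9y_f)$, summed over the mirrors of the roots $f\in We$. By Corlette's theorem,
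$$\int_Y|\nabla F|^2-8nF^2\ \ge\ -\frac{8n}q\Bigl(\int_YF\Bigr)^2.\tag{6.1}$$
We unfold one factor of $F$. The Gaussian decay makes all the resulting sums absolutely convergent, and in particular $F\in H^1(Y)$.

Volume around $e^\perp$ is a constant times $d\sigma=y(1+y)^{2n-1}dy$. We divide (6.1) by this constant. By Siegel's formula the right side becomes $-\alpha T/q$, where
$$T=\frac{8n(2\pi^2)^{n+1}}{24\,(2n-1)!}\Bigl(\int e^{-9y}d\sigma\Bigr)^2 .$$
On the left side the mirror $e^\perp$ itself contributes
$$K_*=\int\bigl(324y(1+y)-8n\bigr)e^{-18y}\,d\sigma .$$

For any other mirror write $f=ea+f'$ with $0\ne f'\in e^\perp$, and put $u=t^2=|a|^2$. With $b=\langle e|x\rangle$ and $b'=\langle f|x\rangle$ we have
$$\nabla y_e\cdot\nabla y_f=4\bigl(|b|^2|b'|^2+\operatorname{Re}\bar bab'\bigr).$$
Siegel's formula for $f'$, averaged over the mirror $e^\perp$, gives $(b,b')$ the measure
$$\alpha\,\frac{(2\pi^2)^n}{(2n-3)!}\bigl(1-u+|b|^2+|b'|^2-2\operatorname{Re}\bar bab'\bigr)_+^{2n-3}\,\frac{db\,db'}{\pi^4}.$$
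Rotate $b'$ so that $a=t$, and put $\xi=|b-b'|^2/2$ and $\zeta=|b+b'|^2/2$. All the short mirrors with a given $u$ then contribute $\alpha\,r(u)K(u)$, where
$$K(u)=\frac{(2\pi^2)^n}{(2n-3)!}\int_0^\infty\!\!\int_0^\infty\xi\zeta\,\bigl[81(\xi^2+\xi\zeta+\zeta^2+2t\zeta-2t\xi)-8n\bigr]\,e^{-9\xi-9\zeta}\,\bigl(1-u+(1+t)\xi+(1-t)\zeta\bigr)_+^{2n-3}d\xi\,d\zeta .$$
For $u\ge1$, taking the last parenthesis as a new variable reduces this to gamma integrals. With $h=2n-10$ and
$$Q(t)=81t^2-9t-h^2-18+(h-1)/t-1/t^2,$$
the result is
$$K(u)=\frac{(2\pi^2/81)^n(1+t)^{2n-1}e^{9-9t}}{36t^2}\Bigl[(t-1)Q'-(9t+h-1/t)Q\Bigr].$$

For $t\ge2$ we have $Q'<162t<9Q$, so $K(u)<0$. Each $\Gamma_e$-orbit of mirrors with such a $u$ contributes a positive multiple of $K(u)$, so these may be discarded. By Lemma 4.2 all mirrors with $u\le3$ occur in $F$. To two decimals the remaining terms are:

| $n$ | $K_*$ | $K(0)/24$ | $K(1)$ | $K(2)$ | $4K(3)$ | $T$ |
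|---|---|---|---|---|---|---|
| 4 | 0.24 | 0.10 | −3.46 | −0.65 | −0.50 | 4.70 |
| 6 | 0.58 | 1.00 | −5.96 | −1.93 | −2.23 | 10.20 |
| 7 | 1.06 | 1.31 | −5.57 | −2.87 | −4.31 | 13.41 |
| 8 | 2.13 | 1.22 | −3.49 | −3.85 | −7.82 | 18.46 |

By (3.1) and (3.3), every $\alpha$ here lies in $[0.93,1.07]$. In each row the left side of (6.1) is therefore less than $-1.07\,T/2$. Hence $q<2$. ∎

## 7. Pairs of short roots

From now on $17\le n\le60$ for $\mathcal E$, and $9\le n\le70$ for $\mathcal H$.

A *pair of type $a$*, where $|a|>1$, is a pair of short roots $(e,f)$ with $\langle e|f\rangle=a$ that spans a primitive sublattice. There are finitely many $\Gamma$-orbits of such pairs. We choose one at random, with probability inversely proportional to the order of its stabilizer. Call the pair *bad* if $f\notin We$, and let $P(a)$ be the probability of this.

The number $P(a)$ is unchanged by conjugation of $a$, by multiplication by units on either side, and by automorphisms of $\mathcal R$. Over $\mathcal H$ these operations generate the Weyl group of $F_4$.

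For $\nu\ge15$ and $s>0$ define
$$\beta=\frac{\nu!}{(\gamma s)^\nu},\qquad\epsilon=C_d\,(0.28\beta)^{1-(3d+1)/\nu},\qquad C_1=7.3,\quad C_2=43 .$$
Both are log-convex in $\nu$. So the numerical bounds below need only be checked at the two ends of the range of $n$.

**Lemma 7.1.** *(i) Put $D=|a|^2-1$. For a random pair $(e,f)$ of type $a$, let $Z$ count the short roots $g$ with prescribed inner products with $e$ and $f$, such that $e,f,g$ span a primitive sublattice. Suppose the component of $g$ orthogonal to $e,f$ has norm $s>0$. Then, with $\nu=d(n-1)-1$,*
$$\operatorname{Var}(Z/\mathbb EZ)\le\eta(s,D):=\epsilon+0.28\,\mu D^d\beta ,$$
*where $\mu$ is the number of units $\zeta$ with $s(\zeta-1)\in\mathcal R$.*

*(ii) For a random $x\in X$, let $Z$ count the short roots $f$ with $s\le1+|\langle f|x\rangle|^2\le s+\frac12$. Then $\operatorname{Var}(Z/\mathbb EZ)\le\epsilon+\beta$, with $\nu=dn-1$.*

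*Proof:* (i) The complement $C$ of the pair is positive-definite and cyclic, of dimension $n-1$ and determinant $D$. Projection identifies the roots counted by $Z$ with the primitive vectors of $C^*$ of norm $s$ in one coset of $C$. By Witt's theorem all pairs of type $a$ are equivalent at every prime. So Siegel's formula applies, and it gives
$$\mathbb EZ=\alpha\gamma/(\beta D^d),\qquad\alpha>0.99 .$$

Pairs of proportional vectors contribute at most $\mu/\mathbb EZ\le0.28\mu D^d\beta$ to $\mathbb EZ^2/(\mathbb EZ)^2$. The other pairs contribute
$$\operatorname{covol}(\mathcal R)\sum_{c\in s+\mathcal R}w(c)S(c).\tag{7.1}$$
Here $w$ is the probability density of $\langle v|v'\rangle$ for independent uniform vectors of norm $s$ in $\mathbb K^{n-1}$. Similarly $S=\prod S_p$, where $S_p$ is the density of $\langle v|v'\rangle$ for independent primitive vectors of norm $s$ in the $p$-adic coset.

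We apply Poisson summation with the characters $c\mapsto\exp(2\pi i\operatorname{Tr}\varpi^{-1}\xi c)$, for $\xi\in\mathcal R\otimes\mathbb Q$. It shows that (7.1) is at most
$$1+\sum_{\xi\ne0}|\hat w(\xi)|\,|\hat S(\xi)| .$$
Write $\xi=mh^{-1}$, where $h\mathcal R=\{c\in\mathcal R:\xi c\in\mathcal R\}$.

We have $\hat w(\xi)=\nu!(2/z)^\nu J_\nu(z)$ with $z=2\gamma s|\xi|$. Landau's bound $|J_\nu|\le0.675\,\nu^{-1/3}$ [10] gives
$$|\hat w(\xi)|\le\min\bigl(1,\ 0.28\beta\,|h/m|^\nu\bigr).$$

To bound $\hat S_p$, write $C_p=C_0\oplus U$ with $U$ selfdual of dimension $n-2$, and fix the $C_0$-components of $v$ and $v'$. Let $N_p$ be the $p$-part of $|h|^2$. The character induces a perfect pairing between two quotients of $U$, each of order $A=N_p^{d(n-2)}$. Its matrix has operator norm $A^{1/2}$.

Consider the measure on either quotient whose mass is the local density of the required norm. Its total mass is at most $\alpha_p^+$. Each of its atoms is at most $N_p\alpha_p^+/A$, by (3.3) applied to a rescaled translate of $U$. Its squared $\ell^2$ norm is at most the product of these bounds. Hence
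$$|\hat S_p(\xi)|\le(\alpha_p^+/\alpha_p)^2N_pA^{-1/2}.$$
By (3.1)–(3.3) it follows that $|\hat S(\xi)|\le C'|h|^{-2k}$, where $k=(\nu-d-1)/2$, and $C'=1.005$ for $\mathcal E$ and $1.035$ for $\mathcal H$.

Put $x_m=|m|^2(0.28\beta)^{-2/\nu}$. The term for $\xi$ is at most $C'\max(|h|^2,x_m)^{-k}$. There are at most $x^d$ right ideals $h\mathcal R$ with $|h|^2\le x$. So the sum over $h$ is at most $C'\frac k{k-d}x_m^{d-k}$, and the whole sum is at most
$$C'\frac k{k-d}\,(0.28\beta)^{1-(3d+1)/\nu}\sum_{m\ne0}|m|^{3d+1-\nu}.$$
For $\nu\ge15$ the last sum is less than $6.02$ over $\mathcal E$ and $27.4$ over $\mathcal H$. The total is therefore at most $\epsilon$.

(ii) Apply the same argument to $L$. Writing $f=xb+f_\perp$, we have $\langle f|f'\rangle=\langle f_\perp|f'_\perp\rangle-\bar bb'$. So $w$ is replaced by an average of translates of the densities for spheres of norm at least $s$ in $\mathbb K^n$. The same Fourier bounds hold. Finally $\mathbb EZ\ge\alpha\gamma^{d+1}/2\beta$, so proportional pairs contribute at most $\beta$. ∎

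We now join pairs by short chains. The pair $(e,f)$, of type $a$, is the *new edge* of the chain, and the links are its *old edges*. We use two configurations, each of dimension $3$, and write $-A$ for the determinant.

A *triangle* consists of short roots $e,g,f$ with $\langle g|e\rangle=\langle g|f\rangle=b$. It has two old edges of type $b$, and
$$A=|a|^2-1+2|b|^2(1-\operatorname{Re}a).$$

A *parallelogram* consists of short roots $e,g,g',f$ with $f=e-g+g'$. Its old edges have types
$$\langle g|e\rangle=b_1,\qquad\langle g|g'\rangle=b_2,\qquad\langle f|g'\rangle=b_3,$$
where $\operatorname{Re}b_1=\operatorname{Re}b_3$. This determines $\tau=\langle e|g'\rangle=b_2+b_3-1$, and
$$a=b_2+b_3-\bar b_1,\qquad A=|b_1|^2+|b_2|^2+|\tau|^2-1-2\operatorname{Re}(b_1\tau\bar b_2).$$

In both cases any edge, together with one further vertex, is a basis. For an edge of type $c$, put $D_c=|c|^2-1$ and $\eta_c=\eta(A/D_c,D_c)$.

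**Lemma 7.2.** *For either configuration,*
$$P(a)\le\sqrt{\eta_aP(a)}+\sum_{\text{old edges }b}\Bigl(P(b)+\sqrt{\eta_bP(b)}\Bigr).$$

*Proof:* Choose a random primitive configuration, again weighting orbits inversely to their stabilizers. The distribution of its edge of type $c$ has density $Z/\mathbb EZ$ with respect to a random pair of that type. By Lemma 7.1 and Cauchy–Schwarz, the probability that this edge is bad differs from $P(c)$ by at most $\sqrt{\eta_cP(c)}$. If the new edge is bad, so is some old edge. ∎

**Lemma 7.3.** *Over $\mathcal E$ we have $P(a)\le3.9\cdot10^{-5}$ for $2<|a|\le1000$. Over $\mathcal H$ we have $P(a)\le0.14$ for $13\le|a|\le540$.*

*Proof:* Over $\mathcal E$, apply Lemma 7.2 to the rows of Table 7.1 in order. The first five are parallelograms with $b_3=b_1$, and the rest are triangles. The old edges of the first row are never bad, by Lemma 4.2. In later rows each old edge is equivalent to an earlier new edge, and has $A/D_b\ge13$ and $\eta_b\le10^{-9}$.

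| $b_1$ or $b$ | $b_2$ | $a$ | $A$ | $10^9\eta_a\le$ | $10^9P(a)\le$ |
|---|---|---|---|---|---|
| $(-3+\theta)/2$ | $-2$ | $-2+\theta$ | 51 | 120 | 120 |
| $(-5+\theta)/2$ | $(-5+\theta)/2$ | $(-5+3\theta)/2$ | 136 | 4 | 440 |
| $(-5+\theta)/2$ | $(-7+\theta)/2$ | $(-7+3\theta)/2$ | 201 | 5 | 790 |
| $(-5+\theta)/2$ | $-4+\theta$ | $-4+2\theta$ | 265 | 20 | 1240 |
| $(-5+\theta)/2$ | $-5+\theta$ | $-5+2\theta$ | 351 | 21 | 1730 |
| $-5+2\theta$ | | $-9$ | 820 | 13 | 3800 |
| $9$ | | $-19$ | 3600 | 19 | 8200 |
| $19$ | | $-81$ | 65764 | 25 | 17300 |

*Table 7.1.*

For general $a$, multiply by a unit to make $\operatorname{Re}a$ as small as possible, so that $\operatorname{Re}a\le-\frac{\sqrt3}2|a|$.

- If $15\le|a|\le1000$, use the triangle with $b=81$. Then $A/D_a\ge12.36$, $\eta_a\le4\cdot10^{-7}$ and $\eta_b\le10^{-9}$. This gives $P(a)\le3.9\cdot10^{-5}$.
- If $3\le|a|\le15$, use $b=9$. Then $A/D_a\ge10.3$ and $A/D_b\ge8.2$, so $\eta_a\le1.5\cdot10^{-8}$ and $\eta_b\le1.2\cdot10^{-5}$. This gives $P(a)\le2.2\cdot10^{-5}$.
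- The only other case is $|a|^2=7$, which is the first row.

Over $\mathcal H$, start with the parallelograms of Table 7.2, written in the basis $1,i,j,k$.

| $b_1$ | $b_2$ | $b_3$ | $a$ | $A/D_a$ |
|---|---|---|---|---|
| $\frac12(-3,1,1,1)$ | $-2$ | $\frac12(-3,1,-1,-1)$ | $(-2,1,0,0)$ | $55/4$ |
| $(-2,1,0,0)$ | $(-2,0,1,0)$ | $(-2,0,0,1)$ | $(-2,1,1,1)$ | $82/6$ |
| $\frac12(-5,1,1,1)$ | $b_1$ | $\frac12(-5,1,1,-1)$ | $\frac12(-5,3,3,1)$ | $135/10$ |
| $(-3,1,1,0)$ | $b_1$ | $(-3,-1,0,1)$ | $(-3,1,2,1)$ | $226/14$ |
| $\frac12(-7,3,1,1)$ | $b_1$ | $\frac12(-7,-1,3,-1)$ | $\frac12(-7,5,5,1)$ | $338/24$ |
| $\frac12(-9,3,3,1)$ | $b_1$ | $\frac12(-9,3,-1,-3)$ | $\frac12(-9,9,5,-1)$ | $660/46$ |

*Table 7.2.*

In each row after the first, the old edges are $F_4$-equivalent to the preceding new edge. Continue with triangles whose new edges are $-8,-10,-15,-31,-101$. Finish with the triangle having $b=101$ and the given $a$, normalized so that $\operatorname{Re}a\le-|a|/\sqrt2$.

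Every $\eta$ that occurs is at most $10^{-6}$. If $P=10^{-6}x^2$, a step with $m$ old edges replaces $x$ by at most $\sqrt m\,(x+\frac12)+\frac12$. The first row gives $x\le1$. Five steps with $m=3$ and six with $m=2$ then give $x<364$. ∎

## 8. The reflection groups

We first prove the substitute for Corlette's theorem in the complex case. In the next three lemmas $\mathcal R=\mathcal E$ and $n\ge17$. The spherical function on $\mathbb CH^n$ with eigenvalue $c(2n-c)$ is
$$\varphi_c(\ell)=(\cosh\ell)^{-c}\,{}_2F_1\bigl(\tfrac c2,\tfrac c2;n;\tanh^2\ell\bigr).\tag{8.1}$$

**Lemma 8.1.** *The nonzero spectrum of $\Delta$ on $X$ is at least $\lambda_1=\frac65(2n-\frac65)$.*

*Proof:* For congruence quotients of $\mathbb CH^2$ the corresponding bound $84/25$ is [4, Théorème 1], and is essentially due to Harris and Li [9]. By the theorem of Burger and Sarnak [6], a representation in the automorphic dual of $SU(L)$ restricts to one supported in the automorphic dual of $SU(I_{2,1})$.

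Suppose $c(2n-c)$ is in the spectrum of $X$, with $0<c\le n$. Then the restriction of $\varphi_c$ to $\mathbb CH^2$ is an average of spherical functions with eigenvalue $0$ or at least $84/25$. It tends to zero, so the eigenvalue $0$ does not contribute. Thus $\varphi_c=O(e^{-6\ell/5})$, and (8.1) gives $c\ge6/5$. ∎

Let $\Pi$ be the spectral projection of $L^2(Y)$ for the interval $[0,\,0.12n]$.

**Lemma 8.2.** *Let $f=\Pi f$ be real, and let $S\subseteq X$ have volume at most $1/27$. Then the integral of $|\nabla f|^2$ over the preimage of $S$ is at most $0.811\,\|\nabla f\|^2$.*

*Proof:* Split the Hessian of $f$ into its parts $H^+$ and $H^-$ that commute and anticommute with the complex structure. The Ricci curvature is $-2(n+1)$, so Bochner's formula and the Kähler identities give
$$\|H^+\|^2=\tfrac12\|\Delta f\|^2,\qquad\|H^-\|^2=\tfrac12\|\Delta f\|^2+2(n+1)\|\nabla f\|^2 .$$
These hold on the whole domain of $\Delta$, because $Y$ is complete. The eigenvalues of $H^+$ come in equal pairs and those of $H^-$ in opposite pairs. So at each point the operator norm of the Hessian is at most $(|H^+|+|H^-|)/\sqrt2$.

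Define $g\ge0$ on $X$ by letting $g^2$ be the sum of $|\nabla f|^2$ over the fiber. Then $\|g\|=\|\nabla f\|$ and $\|\Delta f\|^2\le0.12n\|g\|^2$. Hence
$$\|\nabla g\|\le\bigl(\sqrt{0.03n}+\sqrt{1.03n+1}\,\bigr)\|g\|\le0.8\sqrt{\lambda_1}\,\|g\| ,$$
where the last inequality uses $n\ge17$.

By Lemma 8.1, the angle in $L^2(X)$ between $g$ and the constants is at most $\arcsin0.8$. The angle between the constants and $L^2(S)$ is at least $\pi/2-\arcsin27^{-1/2}$. Therefore
$$\|g1_S\|^2\le\sin^2\bigl(\arcsin0.8+\arcsin27^{-1/2}\bigr)\|g\|^2\le0.811\|g\|^2.\qquad∎$$

**Lemma 8.3.** *If $\Omega\subseteq Y$ has volume $1$ and $\|(1-\Pi)1_\Omega\|^2<3\cdot10^{-4}$, then $q=1$.*

*Proof:* Put $\delta=0.09$. Define a $C^1$ function $V$ by
$$V(y)=\frac\delta2-\frac{2\delta}{1-2\delta}\Bigl(y-\frac12\Bigr)^2\quad\text{for }\delta<y<1-\delta,$$
and $V(y)=\operatorname{dist}(y,\{0,1\})^2$ otherwise. Then $V(y)\le\operatorname{dist}(y,\{0,1\})^2$ everywhere, and $V\ge\delta^2$ on the middle interval.

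Let $f_t=e^{-t\Delta}\Pi1_\Omega$ and $v(t)=\int_YV(f_t)$. Then $v(0)<3\cdot10^{-4}$. As long as $v(t)\le3\cdot10^{-4}$, the set $\{\delta<f_t<1-\delta\}$ has volume at most $1/27$, and so does its image in $X$. Lemma 8.2 then gives
$$v'(t)=-\int_YV''(f_t)|\nabla f_t|^2\le-2\Bigl(1-\frac{0.811}{0.82}\Bigr)\|\nabla f_t\|^2\le0.01\,\frac d{dt}\|f_t\|^2 .$$
In particular $v$ does not increase, so this holds for all $t$. Integrating gives
$$\|f_t\|^2\ge\|f_0\|^2-100\,v(0)>0.96 .$$
But $f_t$ converges to the projection of $1_\Omega$ onto the square-integrable constants, whose squared norm is $1/q$. Hence $q=1$. ∎

*Proof of Theorem 1.1:* By Section 4 and Propositions 5.4 and 6.1, we may suppose that $n$ is in the range of Section 7. Take
$$s=8.5,\ \cosh\ell=29\ \text{ over }\mathcal E;\qquad s=13.5,\ \cosh\ell=10\ \text{ over }\mathcal H .$$
Let $\bar F=Z/\mathbb EZ$ be the function on $X$ from Lemma 7.1(ii). Then $\|\bar F-1\|^2\le\eta$, with $\eta=2\cdot10^{-7}$ and $10^{-6}$ respectively. Define $F$ on $Y$ by the same formula and normalization, counting only the roots in $We$. Since $\Gamma_e\subseteq W$, the sum of $F$ over a fiber is $\bar F$. In particular $\int_YF=1$.

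Let $\mathsf M$ be the operator that averages over spheres of radius $\ell$. Unfolding writes $\langle\bar F,\mathsf M\bar F\rangle$ as a sum of nonnegative terms, one for each $\Gamma$-orbit of pairs $(f,f')$ of short roots. The terms with $f'\in Wf$ add up to $\langle F,\mathsf MF\rangle$. Let $\kappa$ be the proportion due to the other terms. Then
$$\langle F,\mathsf MF\rangle\ge(1-\kappa)(1-\eta).\tag{8.2}$$

We bound $\kappa$. For fixed $a=\langle f|f'\rangle$ with $|a|>1$, the terms are inversely proportional to the orders of the stabilizers. The two mirrors are at distance $\operatorname{arccosh}|a|$. So the terms vanish unless
$$|a|\le\cosh(2R+\ell)\le e^{2R}\cosh\ell,\qquad\cosh^2R=s+\tfrac12 .$$
This bound is less than $1000$ over $\mathcal E$ and $540$ over $\mathcal H$.

The span of a pair is imprimitive just when $f'-fa$ is imprimitive in $f^\perp$. By Siegel's formula, such pairs have relative mass at most $1.1\sum|h|^{2-2dn}$, summed over the maximal right ideals $h\mathcal R$. This is less than $10^{-7}$ over $\mathcal E$ and $10^{-4}$ over $\mathcal H$.

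*The Hurwitz case.* We must also bound the terms with $|a|<13$. Let $x,x'$ be the ends of a geodesic segment of length $\ell$, with unit tangents $v,v'$. A root counted at $x$ has the form $f=xb+vc+f_\perp$, where
$$z=1+|b|^2=|c|^2+f_\perp^2\in[13.5,14].$$
Write $f'$ similarly at $x'$. Then
$$a=-\tfrac12e^\ell(\bar b-\bar c)(b'+c')-\tfrac12e^{-\ell}(\bar b+\bar c)(b'-c')+\langle f_\perp|f'_\perp\rangle .$$
If $|c|^2\le z/4$ and $|c'|^2\le z'/4$, this gives $|a|>28-1-14=13$.

On average, the roots with $|c|^2>z/4$ form the proportion $(3/4)^{2n-2}(n+1)/2<0.051$ of those counted. Using $\|\bar F-1\|\le10^{-3}$, we see that the terms with $|a|<13$ make up less than $0.106$ of the total. Lemma 7.3 now gives $\kappa<0.25$.

The spherical function on $\mathbb HH^n$ with eigenvalue $8n$ is $\cosh^{-2}\ell$, and it dominates those with larger eigenvalues. So (8.2) and Corlette's theorem give
$$0.74<\langle F,\mathsf MF\rangle\le\frac1q+\frac{1+\eta}{100}.$$
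Hence $q=1$.

*The Eisenstein case.* Lemmas 4.2 and 7.3 give $\kappa+2\eta\le4\cdot10^{-5}$. Choose a measurable $\Omega\subseteq Y$ containing, in each fiber, one point where $F$ is largest. It has volume $1$. Put $\sigma=\|\bar F\|^2-\|F\|^2\ge0$. If $F_1\ge F_2\ge\cdots$ are the values of $F$ on a fiber, then
$$\Bigl(\sum_{i>1}F_i\Bigr)^2+\sum_{i>1}F_i^2\le\Bigl(\sum_iF_i\Bigr)^2-\sum_iF_i^2 .$$
Therefore $\|F-1_\Omega\|\le\sqrt\sigma+\sqrt\eta$.

On the range of $1-\Pi$ we have $\mathsf M\le\varphi_{0.06}(\ell)<0.82$. So (8.2) gives
$$0.18\,\|(1-\Pi)F\|^2\le\langle F,(1-\mathsf M)F\rangle\le4\cdot10^{-5}-\sigma .$$
By Cauchy–Schwarz,
$$\|(1-\Pi)1_\Omega\|\le\sqrt\eta+\sqrt\sigma+\sqrt{\frac{4\cdot10^{-5}-\sigma}{0.18}}\le\sqrt\eta+\sqrt{4\cdot10^{-5}\Bigl(1+\frac1{0.18}\Bigr)}<0.0167 .$$
The square of this is less than $3\cdot10^{-4}$. Lemma 8.3 gives $q=1$, which completes the induction. ∎

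*Remark:* The upper limits come from the first few parallelograms. The first one in Table 7.1 needs vectors of norm $17/2$ in a typical lattice coset of dimension $n-1$, and these become scarce as $n$ grows. Chains of larger determinant would extend the theorem. No fixed finite list of chains can make this argument work in all dimensions.
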